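\documentclass{llncs}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage{hyperref}

\newcommand{\CC}{\textsf{Correlation Clustering}}
\newcommand{\MMD}{\textsf{Min Max Disagreements}}
\newcommand{\MLD}{\textsf{Min Local Disagreements}}
\newcommand{\MMST}{\textsf{Min Max $s$--$t$ Cut}}
\newcommand{\MMMW}{\textsf{Min Max Multiway Cut}}
\newcommand{\MMM}{\textsf{Min Max Multicut}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\cell}{\mathrm{cell}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\head}[1]{\vspace{5pt}\noindent{\bf #1}}

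\begin{document}
\pagestyle{plain}

\title{Polylogarithmic Local Guarantees for Graph Cuts and Clustering in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
In {\CC} with local guarantees, a clustering of a signed graph is judged by the weight of misclassified edges at each node. On general weighted graphs, the best published approximation for minimizing the largest such weight is the $O(\sqrt n)$ bound of Charikar, Gupta and Schwartz, even in the special case of {\MMST}. We prove three results: $(1)$ a randomized \emph{polynomial time} algorithm approximates this objective, and every monotone symmetric norm of the nodes' disagreements, within $\log^{O(1)}n$; $(2)$ the same holds when the nodes are replaced by polynomially many arbitrary cost functions on the edges; and $(3)$ the Sherali--Adams hierarchy needs $\Omega(\log n/\log\log n)$ rounds, and hence superpolynomial size, to give such a guarantee. Our algorithm avoids this barrier by growing a lifted relaxation adaptively. An energy argument shows that the relaxation stops growing at polynomial size.
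\end{abstract}

\section{Introduction}\label{sec:intro}

An instance of {\CC} \cite{BBC04} is a graph $G=(V,E^+\cup E^-)$ on $n$ nodes with weights $c_e\ge 0$. A partition of $V$ into clusters \emph{misclassifies} the $+$ edges that it separates and the $-$ edges that it keeps together. Giving the $-$ edges very large weights turns them into separation requirements, so the model contains minimum $s$--$t$ cut, multiway cut and multicut. The total misclassified weight can be approximated within $O(\log n)$ \cite{CGW05,DEFI06}.

A clustering of small total cost may still place most of that cost on one node. Puleo and Milenkovic \cite{PM16} therefore proposed objectives that account for each node separately, and Charikar, Gupta and Schwartz \cite{CGS17} began their study on general weighted graphs.

\head{Local Minimization of Disagreements and Graph Cuts:}
For a clustering $\cS$, let $\mathrm{disagree}_{\cS}(u)$ be the weight of the misclassified edges that touch $u$. {\MMD} asks to minimize $\max_u \mathrm{disagree}_{\cS}(u)$. Its special cases {\MMST}, {\MMMW} and {\MMM} ask to separate the terminals while cutting little weight at every node. {\MLD} asks to minimize $f$ of the vector $(\mathrm{disagree}_{\cS}(u))_{u\in V}$, for a given function $f$ such as an $\ell_q$ norm.

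On complete unweighted graphs these problems have constant factor approximations \cite{PM16,CGS17,KMZ19}, and a single clustering can even serve all norms at once \cite{DMN23,CLY24}. Much less is known for general graphs. Charikar {\em et al.}~\cite{CGS17} gave an $O(\sqrt n)$-approximation for {\MMD} and showed that its natural LP and SDP have integrality gap $n/2$. Kalhan, Makarychev and Zhou \cite{KMZ19} obtained $\tilde O(n^{1/2-1/(2q)})$ for the $\ell_q$ norm, with a nearly matching gap for their relaxation. They also showed that it is NP-hard to approximate {\MMST} within a factor below $2$. Better ratios are known under assumptions on the input \cite{JKMM21,RSDON26}, but the recent account in \cite{RSDON26} still lists $O(\sqrt n)$ as the best general bound. The basic question is whether local guarantees are polynomially harder to obtain than global ones. We show that they are not.

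\head{Many Cost Functions:}
It is convenient to work in a wider setting. We are given $p$ nonnegative cost functions $c^1,\dots,c^p$ on the edges, and $\cost(\cS)\in\mathbb{R}_+^p$ lists the total cost of the misclassified edges under each of them. Local objectives arise by taking one function per node, equal to $c_e$ on the edges at that node and to $0$ elsewhere. The setting also contains robust $s$--$t$ cut, which minimizes the largest of the $p$ costs. That problem has no $\log^{1-\varepsilon}p$-approximation unless NP has quasi-polynomial time algorithms \cite{KZ09}. For the analogous path problem, the published polylogarithmic approximations take quasi-polynomial time \cite{LXZ24,TV26}.

\head{Our Results:}
The conditions on $f$ below are spelled out in Section~\ref{sec:prelim}. They hold for every monotone symmetric norm.

\begin{theorem}\label{thm:local}
On general weighted graphs, {\MMD} has a randomized polynomial time $\log^{O(1)}n$-approximation. So does {\MLD} for every monotone, scaling, convex and symmetric $f$ given by a value oracle.
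\end{theorem}

\noindent The theorem extends to {\MMST}, {\MMMW} and {\MMM}, and to their versions with other norms. It follows from a statement that does not mention $f$. Let $\Top_k$ denote the sum of the $k$ largest entries of a vector.

\begin{theorem}\label{thm:main}
There is a randomized polynomial time algorithm that receives a signed graph with $p$ cost functions and outputs a list of clusterings with the following property. For every clustering $\cS$, with probability at least $1/2$ some $\cC$ in the list satisfies
\[
\Top_k(\cost(\cC))\le \alpha\cdot\Top_k(\cost(\cS))\quad\text{for all }k,\qquad\text{where }\alpha=O(\log^{51}(n+p)).
\]
\end{theorem}

\noindent We have not optimized the exponent of the logarithm or the degree of the polynomial. Both are large, and the algorithm is not practical. Some condition on $f$ beyond monotonicity, scaling and convexity is needed. These three conditions allow Lov\'asz extensions of monotone submodular functions. After subdividing the edges, such functions express $s$--$t$ cut with submodular edge costs, for which the value oracle model forces a polynomial ratio \cite{JB17}.

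Our algorithm uses conditioning, as in the Sherali--Adams hierarchy \cite{SA90}. The hierarchy itself cannot prove Theorem~\ref{thm:local}, since a polylogarithmic gap requires $\Omega(\log n/\log\log n)$ rounds.

\begin{theorem}\label{thm:gap}
For all integers $r\ge1$ and $N\ge2$ there is an instance of {\MMST} with $O(N^{2r+3})$ nodes on which $r$ rounds of Sherali--Adams, applied to the natural LP, have integrality gap $\Omega(N/r)$.
\end{theorem}

\noindent Table~\ref{tab:results} compares our ratios with earlier ones.

\begin{table}[ht]
\caption{Polynomial time approximations on general weighted graphs.\label{tab:results}}
\begin{center}\footnotesize
\begin{tabular}{|l|c|c|}
\hline
{\bf Problem} & {\bf This Work} & {\bf Previous Work}\\
\hline
{\MMD} & $\log^{O(1)}n$ & $O(\sqrt n)$ \cite{CGS17}\\
\hline
{\MMST}, \textsf{Multiway Cut}, \textsf{Multicut} & $\log^{O(1)}n$ & $O(\sqrt n)$ \cite{CGS17}\\
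\hline
{\MLD}, $\ell_q$ norm & $\log^{O(1)}n$ & $\tilde O(n^{\frac12-\frac1{2q}})$ \cite{KMZ19}\\
\hline
{\MLD}, symmetric $f$ & $\log^{O(1)}n$ & --\\
\hline
\end{tabular}
\end{center}
\end{table}

\head{Approach and Techniques:}
As in \cite{CGS17}, edges that are long in a fractional solution can pay for themselves. The difficulty is that a threshold cut may cross many short edges at one node.

Our rounding replaces the function to be thresholded by a nearby function that barely changes along short edges. Suppose that $x(u)=\Pr[u\in Z]$ for a random cheap cut $Z$. Then $x(u)=\max_v\Pr[u,v\in Z]$. We add a small random shift to each term of this maximum, so that near most nodes a single term wins. That term comes from conditioning on $v\in Z$, and it has a small range in the region where it wins. We complement it, magnify it, and recurse. The next conditioning is on a rare event, and this pays for the magnification. A maximum is continuous, so the borders between regions cost almost nothing, and each level loses only a factor of $1+O(1/\log n)$. After $O(\log n/\log\log n)$ levels, every cut edge has been long in some conditional solution.

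The main obstacle is the running time, since there are $n^{\Theta(\log n/\log\log n)}$ sequences of conditionings. The rounding needs few of them, but which ones depends on the solution, and adding them changes the solution. We resolve this by conditioning on \emph{averages over sets} of nodes. A small set is responsible for only a small part of the graph. A large set has to be replaced only after many distances have changed. We always take the solution that minimizes a weighted quadratic energy, which bounds the total number of changes in terms of the size of the relaxation. The weights ensure that these changes generate at most half of that size, so the size stays polynomial.

Several ingredients are borrowed. Memoryless shifts and the bound on near ties come from Miller, Peng and Xu \cite{MPX13}; see also \cite{BNS13}. The concentration argument follows the analysis of randomized rounding on trees \cite{GKR00,LXZ24}. The energy argument is in the spirit of weak regularity \cite{FK99}, combined with Rademacher--Menshov dyadic chaining and periodic rebuilding \cite{BS80}. The reduction from symmetric norms to guessed $\Top_k$ thresholds follows Chakrabarty and Swamy \cite{CS19}.

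\head{Paper Organization:}
Section~\ref{sec:prelim} fixes notation and parameters. Section~\ref{sec:alg} presents the algorithm and derives Theorems~\ref{thm:local} and~\ref{thm:main} from a sequence of lemmas. The appendices prove these lemmas and Theorem~\ref{thm:gap}.

\section{Preliminaries}\label{sec:prelim}

A function $f$ on nonnegative vectors is \emph{monotone} if $\bx\le\by$ implies $f(\bx)\le f(\by)$. It is \emph{scaling} if $f(\alpha\bx)\le\alpha f(\bx)$ for all $\alpha\ge0$, and \emph{symmetric} if it is invariant under permutations of the coordinates. If $\Top_k(\bx)\le\Top_k(\alpha\by)$ for all $k$, then $\bx$ is coordinatewise at most a convex combination of permutations of $\alpha\by$ \cite{MOA11}. Hence $f(\bx)\le\alpha f(\by)$ for every monotone, scaling, convex and symmetric $f$.

By adding isolated nodes or zero cost functions we assume that $p=n$. We also assume that $n$ exceeds a large absolute constant, as otherwise we can list all clusterings. Let $K$ be the set of powers of two in $\{1,\dots,n\}$. Positive numbers $(\tau_k)_{k\in K}$ \emph{bound} a clustering $\cS$ if $\Top_k(\cost(\cS))\le k\tau_k$ for all $k\in K$.

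For a function $x$, a distance $d$ and a nonempty set $A\subseteq V$, we write $x(A)$ and $d(u,A)$ for the \emph{averages} of $x(v)$ and $d(u,v)$ over $v\in A$. We use the fact that a convex quadratic function can be minimized exactly over a rational polyhedron in polynomial time \cite{KTK80}.

Let $\Lambda$ be the least power of two that is at least $4\log_2 n$, and set
\begin{align*}
\gamma&=\Lambda^{-1}, & R&=\Lambda^{-11}, & \omega&=\Lambda^{-23}, & \rho_j&=16^{-j}\Lambda^{-25},\\
\delta&=\Lambda^{-30}, & \zeta&=4R\omega, & \theta&=\Lambda^{-36}, & \eta&=\Lambda^{-93}.
\end{align*}
Each level of the recursion magnifies distances by $1/R$, and an edge of length at most $\theta$ counts as short. The depth $L$ is the least integer with $R^L\le n^{-2}$. Since $L=o(\Lambda)$ and $R^{-L}\le n^2\Lambda^{11}$, we have
\begin{equation}\label{eq:params}
(1+9\gamma)^L\le2,\qquad 4(L+1)\le\Lambda,\qquad \eta^{-L}\le n^{18}.
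\end{equation}

\section{Local Minimization of Disagreements on General Weighted Graphs}\label{sec:alg}

Fix thresholds $(\tau_k)_{k\in K}$. We first define a family of relaxations. The algorithm then has two phases: the first finds a suitable member of the family, and the second rounds its solution.

\subsection{The Relaxation}

A relaxation is indexed by a rooted tree $\cT$ of depth at most $L$, whose elements we call \emph{views}. We write $|\sigma|$ for the depth of a view $\sigma$. The root $\emptyset$ has one child $\langle v\rangle$ for each $v\in V$. Every child of any other view is labeled by a pair $(A,B)$ of nonempty subsets of $V$. Different children may have the same label.

Each view $\sigma$ has a \emph{mass} variable $M_\sigma$ and distance variables $d_\sigma(u,v)$. At the root, $M_\emptyset=1$ and $d=d_\emptyset$ is the usual clustering metric. Every other view also has variables $x_\sigma(u)$. In an integral solution, $x_\sigma$ is $M_\sigma$ times the indicator of one side of a cut. Define
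\[
y_\sigma(u,A)=\tfrac12\big(d_\sigma(u,A)+x_\sigma(A)-x_\sigma(u)\big).
\]
This is the fractional version of the event that a random member of $A$ lies on that side and $u$ does not.

For $e=(u,v)\in E^+$ let $\err_\sigma(e)=d_\sigma(u,v)$. For $e=(u,v)\in E^-$ let $\err_\emptyset(e)=1-d(u,v)$, and let $\err_\sigma(e)=0$ at all other views. Put $\beta_\emptyset=1$, and $\beta_\sigma=(1+2\gamma)/R$ for $\sigma\ne\emptyset$. A family $(\phi_\sigma(e))_{\sigma,e}$ is \emph{tame} if it is nonnegative and $\phi_\pi(e)\le\beta_\sigma\phi_\sigma(e)$ whenever $\pi$ is a child of $\sigma$.

The linear system $\LP(\cT)$ has the following constraints, for all views $\sigma$, nodes $u,v$, cost functions $i$ and $k\in K$. In (\ref{lp:link}), $\pi$ is any child of $\sigma\neq\emptyset$, and $(A,B)$ is its label.
\begin{align}
&d_\sigma\text{ is a pseudometric on }V,\qquad d_\sigma(u,v)\le M_\sigma,\label{lp:metric}\\
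&|x_\sigma(u)-x_\sigma(v)|\le d_\sigma(u,v)\qquad(\sigma\ne\emptyset),\label{lp:lip}\\
&M_{\langle v\rangle}=\tfrac R2,\qquad x_{\langle v\rangle}(u)=\tfrac R2\,d(u,v),\label{lp:top}\\
&R M_\pi=x_\sigma(A)+2\gamma x_\sigma(B),\qquad R x_\pi(u)=y_\sigma(u,A)+2\gamma y_\sigma(u,B),\label{lp:link}\\
&\err=\lo^{ik}+\hi^{ik}\text{ for tame families of variables }\lo^{ik}\text{ and }\hi^{ik},\label{lp:split}\\
&\textstyle\sum_e c^i_e\,\lo^{ik}_\sigma(e)\le\tau_kM_\sigma,\qquad \sum_{i}\sum_e c^i_e\,\hi^{ik}_\emptyset(e)\le k\tau_k.\label{lp:cost}
\end{align}
The split in (\ref{lp:split}) records whether cost $i$ is below or above $\tau_k$. By (\ref{lp:metric}) and (\ref{lp:lip}), the function $y_\sigma(\cdot,A)$ is $1$-Lipschitz for $d_\sigma$ and is at most $d_\sigma(\cdot,A)$. Therefore, for every child $\pi$ of any view $\sigma$, including the root,
\begin{equation}\label{eq:childlip}
R\,|x_\pi(u)-x_\pi(v)|\le 2d_\sigma(u,v).
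\end{equation}
The system is a relaxation whichever tree we choose (Appendix~\ref{app:valid}).

\begin{lemma}\label{lem:valid}
If the thresholds bound some clustering, then $\LP(\cT)$ is feasible for every $\cT$.
\end{lemma}

\subsection{Growing the Relaxation}

The first phase is deterministic and proceeds in rounds. Each view $\sigma\ne\emptyset$ has a \emph{domain} $U_\sigma\subseteq V$, which only grows, a fixed integer \emph{capacity} $m_\sigma\ge1$, and a \emph{weight} $w_\sigma=m_\sigma^8\,\eta^{|\sigma|}$. The views $\langle v\rangle$ have domain $V$ and capacity $n$, and are regarded as created in round $0$. A view is \emph{live} until it is \emph{retired}. A retired view stays in $\cT$ with all its constraints, but the rounding ignores it. Each round minimizes the energy
\[
F=\sum_{\sigma\in\cT\setminus\{\emptyset\}}w_\sigma\sum_{(u,v)\in U_\sigma\times U_\sigma}\big(\max\{0,\,1-d_\sigma(u,v)\}\big)^2
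\]
over $\LP(\cT)$. With one auxiliary variable per term, this is a convex quadratic program.

\head{Updates:}
If $\sigma$ exists and $u,v\in U_\sigma$ at the start of round $t\ge 1$, let $\Delta^t_\sigma(u,v)=\min\{1,d_\sigma(u,v)\}$ for the minimizer found in that round. In all other cases let $\Delta^t_\sigma(u,v)=1$, even when $u=v$. Then $\Delta^t_\sigma$ is symmetric and satisfies the triangle inequality on all of $V$.

For each entry $(\sigma,u,v)$ we store a value, initially $1$. If $\Delta^t_\sigma(u,v)$ differs from the stored value by more than $\delta$, it replaces the stored value. We call this an \emph{update} at $\sigma$.

\head{Centers and Cells:}
Consider a view $\sigma$ with $1\le|\sigma|<L$ and capacity $m\le n$. Let $J$ be the least $j\ge0$ with $2^{2^j}\ge m$. The \emph{scales} of $\sigma$ are $j=0,\dots,J$, with sizes $s_j=\lceil m/2^{2^j}\rceil$. Thus $s_J=1$, and $2^J\le\Lambda$ gives
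\begin{equation}\label{eq:scales}
J\le\log_2\Lambda,\qquad (\Lambda^3+3)\zeta\le\delta\le\gamma\rho_J .
\end{equation}
The view keeps a family of \emph{centers} at each scale. A center $A$ is a set of nodes together with its scale $j(A)$. To \emph{rebuild} scale $j$ in round $t$ we do the following.
\begin{enumerate}
\item Retire the children $(A,B)$ with $j(B)=j$, and all their descendants.
\item Replace the centers of scale $j$ by a maximal family of disjoint sets of size $s_j$, each contained in some ball $\{v:\Delta^t_\sigma(u,v)\le\rho_j\}$. Such a family is found greedily.
\item For each new center $B$ and each center $A$ with $j(A)\le j$, create a child $(A,B)$ with empty domain and capacity $m_j$. Here $m_0=m$, and $m_j=\min\{m,4s_{j-1}\}$ for $j\ge1$.
\end{enumerate}
A new view has no centers, and all its scales count as rebuilt in the round of its creation. The \emph{cell} in round $t$ of a center $B$ of scale $j$ is
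\begin{align*}
\cell^t(B)=\big\{u:\ &\Delta^t_\sigma(u,B)\le6\rho_j,\text{ and}\\
&\Delta^t_\sigma(u,A)>4\rho_{j-1}\text{ for every center $A$ of scale }j-1\big\}.
\end{align*}
The second condition is empty for $j=0$. Centers and cells are subsets of $U_\sigma$.

\begin{algorithm}[ht]
\caption{Growing the Relaxation $(G,(\tau_k))$}\label{alg:grow}
\begin{algorithmic}[1]
\STATE let $\cT$ consist of the root and its $n$ children.
\FOR{$t=1,2,\dots$}
\STATE minimize $F$ over $\LP(\cT)$, and halt if $\LP(\cT)$ is infeasible.
\STATE perform all updates.
\FOR{every $\sigma$ with $1\le|\sigma|<L$ created before round $t$, by increasing depth, skipping retired views}
\IF{for some $j$ there were at least $\delta s_j^2$ updates at $\sigma$ since scale $j$ was last rebuilt}
\STATE take the least such $j$ and rebuild scales $j,j+1,\dots,J$ in this order.
\ENDIF
\STATE add $\cell^t(B)$ to the domain of every live child $(A,B)$ of $\sigma$.
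\ENDFOR
\STATE if no view was created and no domain grew, return $\cT$ and the current solution.
\ENDFOR
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg:grow} describes the whole phase. Three lemmas bound its running time. The first says that a small center is responsible for few nodes during its lifetime. The second says that the minimizer moves little. The third combines them. They are proved in Appendices~\ref{app:capacity}, \ref{app:updates} and~\ref{app:stop}.

\begin{lemma}\label{lem:capacity}
At all times, $|U_\sigma|\le m_\sigma$ for every view $\sigma\neq\emptyset$.
\end{lemma}

\begin{lemma}\label{lem:updates}
Suppose that $T\ge 1$ rounds have been completed. Let $N_\sigma$ be the number of updates at $\sigma$ so far, let $W=\sum_{\sigma\ne\emptyset}w_\sigma m_\sigma^2$, and let $h=\lfloor\log_2T\rfloor+1$. Then $\sum_{\sigma\neq\emptyset} w_\sigma N_\sigma\le2h^2\delta^{-2}W$.
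\end{lemma}

\begin{lemma}\label{lem:stop}
Algorithm~\ref{alg:grow} runs in polynomial time. If it returns a solution, then every live view $\sigma$ with $1\le|\sigma|<L$ has the following properties, where cells refer to the last round.
\begin{enumerate}
\item For every $u\in U_\sigma$, the set $\{u\}$ is a center of scale $J$.
\item The live children of $\sigma$ are the pairs $(A,B)$ of centers with $j(A)\le j(B)$, and the domain of $(A,B)$ contains $\cell(B)$.
\end{enumerate}
\end{lemma}

\subsection{Rounding the Relaxation}

Fix the output of Algorithm~\ref{alg:grow} and discard the retired views. For a child $\pi=(A,B)$ of $\sigma\ne\emptyset$ let
\[
b_\pi=(1-\gamma)x_\sigma(A)+\gamma x_\sigma(B)-8j(A)\rho_0+6\gamma\rho_{j(B)},
\]
and let $b_\pi=0$ for the children of the root. We draw the following independent random variables.
\begin{itemize}
\item Each $\pi\ne\emptyset$ gets a \emph{shift} $\xi_\pi$, where $\Pr[\xi_\pi=a\zeta]=\frac\gamma4(1-\frac\gamma4)^a$ for $a=0,1,\dots$.
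\item Each $\sigma\neq\emptyset$ gets an \emph{offset} $o_\sigma$, uniform among the multiples of $\gamma R\omega$ in $[-\omega,\omega)$.
\end{itemize}
Define the affine map $T_\pi(z)=b_\pi+\xi_\pi-Rz$. Algorithm~\ref{alg:round} computes a perturbed version $\tilde x_\sigma$ of each $x_\sigma$, and clusters the nodes by the perturbed distances at depth $1$.

\begin{algorithm}[ht]
\caption{Rounding $(\cT,\text{ solution of }\LP(\cT))$}\label{alg:round}
\begin{algorithmic}[1]
\STATE draw the shifts and offsets, and give up if some shift exceeds $\Lambda^3\zeta$.
\FOR{every view $\sigma\ne\emptyset$, by decreasing depth, and every $u\in V$}
\IF{$|\sigma|<L$, $M_\sigma\le1$ and $u\in U_\sigma$}
\STATE\label{line:rec} $\tilde x_\sigma(u)\leftarrow o_\sigma+\max\{T_\pi(\tilde x_\pi(u)):\pi\text{ is a child of }\sigma\}$.
\ELSE
\STATE $\tilde x_\sigma(u)\leftarrow x_\sigma(u)$.
\ENDIF
\ENDFOR
\STATE assign each $u$ to the child $\pi$ of the root that maximizes $\lfloor T_\pi(\tilde x_\pi(u))/\zeta\rfloor$, breaking ties by a fixed order.
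\STATE output the resulting clustering $\cC$.
\end{algorithmic}
\end{algorithm}

For the analysis, let $G_\sigma(u)$ be the maximum of $T_\pi(x_\pi(u))$ over the children $\pi$ of $\sigma$. A child \emph{nearly wins} at $u$ if $T_\pi(x_\pi(u))\ge G_\sigma(u)-3\zeta$. A view is \emph{regular} if the shifts of its children are at most $\Lambda^3\zeta$ and at most $\Lambda$ of its children nearly win at each node. The next lemma, proved in Appendix~\ref{app:envelope}, is the only place where the rounding uses the centers.

\begin{lemma}\label{lem:envelope}
Let $\sigma$ be regular, with $1\le|\sigma|<L$ and $M_\sigma\le1$, and let $u\in U_\sigma$. Then $|G_\sigma(u)-x_\sigma(u)|\le\gamma\omega/2$. If moreover $x_\sigma(u)\le R/2$, then every child $\pi$ that nearly wins at $u$ satisfies $u\in U_\pi$, $M_\pi\le1$ and $x_\pi(u)\le R/2$.
\end{lemma}

We now identify the views that can affect a given node. Define affine maps by $\Psi_{\langle v\rangle}=T_{\langle v\rangle}$, and by $\Psi_\pi(z)=\Psi_\sigma(o_\sigma+T_\pi(z))$ for a child $\pi$ of $\sigma\ne\emptyset$. The slope of $\Psi_\pi$ is $\pm R^{|\pi|}$. The root is \emph{active} for every node. A child $\pi$ of $\sigma$ is \emph{active} for $u$ if all of the following hold:
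\begin{enumerate}
\item $\sigma$ is regular and is active for $u$;
\item $\pi$ nearly wins at $u$;
\item $\Psi_\pi(z)\in\zeta\mathbb{Z}$ for some $z$ with $|z-x_\pi(u)|\le(1+2\gamma)\omega$.
\end{enumerate}
By (\ref{lp:top}), Lemma~\ref{lem:envelope} and induction on the depth,
\begin{equation}\label{eq:active}
\sigma\ne\emptyset\text{ is active for }u\quad\Longrightarrow\quad u\in U_\sigma,\quad M_\sigma\le1,\quad x_\sigma(u)\le R/2 .
\end{equation}
A view is active for an edge if it is active for both endpoints. Let $\mathcal{G}$ be the event that all views are regular and no view of depth $L$ is active for any node. On this event every mistake can be charged to an active view (Appendix~\ref{app:charge}).

\begin{lemma}\label{lem:charge}
If $\mathcal{G}$ holds, then for every edge $e$ misclassified by $\cC$ there is a view $\sigma$ that is active for $e$ and has $\err_\sigma(e)>\theta$.
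\end{lemma}

The \emph{randomness of} $\sigma$ consists of its offset, if any, and the shifts of its children. The randomness of the views of depth less than $j$ determines, for each view of depth $j$, its map $\Psi$ and the nodes for which it is active. Lemma~\ref{lem:branch} shows that active views thin out at almost exactly the rate at which distances grow. Lemma~\ref{lem:tail} turns this into cost bounds. The proofs are in Appendices~\ref{app:branch} and~\ref{app:tail}.

\begin{lemma}\label{lem:branch}
Let $n_\sigma(u)$ be the number of children of $\sigma$ that are active for $u$. Then $n_\sigma(u)\le\Lambda$, and $\beta_\sigma\Ex[n_\sigma(u)]\le1+7\gamma$ conditioned on any values of the randomness of the views of smaller depth. Moreover, $\Pr[\mathcal{G}]=1-o(1)$.
\end{lemma}

\begin{lemma}\label{lem:tail}
For a cost function $c$ and a tame family $\phi$, let
\[
X(c,\phi)=\sum_e\ \sum_{\sigma\text{ active for }e}c_e\,\phi_\sigma(e).
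\]
Then $\Ex[X(c,\phi)]\le\Lambda\sum_ec_e\phi_\emptyset(e)$. If $\tau>0$ and $\sum_ec_e\phi_\sigma(e)\le\tau M_\sigma$ for all views $\sigma$, then $\Pr[X(c,\phi)>\Lambda^{15}\tau]\le n^{-3}$.
\end{lemma}

\noindent These lemmas give the main theorem.

\begin{proof}[of Theorem~\ref{thm:main}]
We place in the list the connected components of the $+$ edges whose cost vector is nonzero. This clustering has zero cost whenever any clustering does, so assume that $\cost(\cS)\ne0$.

For $k\in K$, let $\tau_k$ be the least integer power of two that is at least $\Top_k(\cost(\cS))/k$. Then $\tau_{2k}\in\{\tau_k,\tau_k/2\}$. Also, $\tau_1$ lies between the smallest positive cost and twice the sum of all costs. Only polynomially many sequences have this form. We run Algorithms~\ref{alg:grow} and~\ref{alg:round} for each of them and add the results to the list. This takes polynomial time by Lemma~\ref{lem:stop}.

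Consider the sequence defined by $\cS$. By Lemma~\ref{lem:valid}, Algorithm~\ref{alg:grow} returns a solution. On the event $\mathcal{G}$, Lemma~\ref{lem:charge} and (\ref{lp:split}) give, for all $i$ and all $k\in K$,
\[
\cost_i(\cC)\le\theta^{-1}\big(X(c^i,\lo^{ik})+X(c^i,\hi^{ik})\big).
\]
By (\ref{lp:cost}) and Lemma~\ref{lem:tail}, with probability $1-o(1)$ we have $X(c^i,\lo^{ik})\le\Lambda^{15}\tau_k$ for all $i$ and $k$. They also give $\Ex\sum_iX(c^i,\hi^{ik})\le\Lambda k\tau_k$. Since $|K|\le\Lambda$, Markov's inequality shows that with probability $1-o(1)$ we have $\sum_iX(c^i,\hi^{ik})\le\Lambda^{15}k\tau_k$ for all $k\in K$. When all these events hold, for every $k\in K$,
\[
\Top_k(\cost(\cC))\le2\theta^{-1}\Lambda^{15}k\tau_k\le4\Lambda^{51}\,\Top_k(\cost(\cS)).
\]
Rounding an arbitrary $k$ down to a power of two loses another factor of $2$. Hence we may take $\alpha=8\Lambda^{51}$.
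\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:local}]
Apply Theorem~\ref{thm:main} with one cost function per node, and return the clustering in the list with the least value of $f$. By Section~\ref{sec:prelim}, it is an $\alpha$-approximation with probability at least $1/2$. Repetition amplifies this probability.

For the cut problems, join each pair that must be separated by a $-$ edge whose weight exceeds $\alpha$ times the total weight of the original edges. Discard the clusterings that misclassify such an edge. The bound on $\Top_1$ shows that the clustering promised by Theorem~\ref{thm:main} is not discarded. For $s$--$t$ cut and multiway cut, merge the clusters without a terminal into the cluster of one terminal. This cuts no additional edge.
\qed
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:valid}}\label{app:valid}

\begin{proof}
Suppose the thresholds bound $\cS$. Let $d(u,v)$ be $1$ if $\cS$ separates $u$ from $v$, and $0$ otherwise. We assign a set $Z_\sigma$ and a mass to each view $\sigma\neq\emptyset$. Let $Z_{\langle v\rangle}$ be the complement of the cluster of $v$, and let $M_{\langle v\rangle}=R/2$. For a child $\pi=(A,B)$ of $\sigma\neq\emptyset$, let
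\[
Z_\pi=V\setminus Z_\sigma,\qquad M_\pi=M_\sigma(q_A+2\gamma q_B)/R,
\]
where $q_A$ and $q_B$ are the fractions of $A$ and $B$ that lie in $Z_\sigma$. Put $x_\sigma=M_\sigma\mathbf{1}_{Z_\sigma}$ and $d_\sigma(u,v)=|x_\sigma(u)-x_\sigma(v)|$. Then $x_\sigma(A)=M_\sigma q_A$ and $y_\sigma(u,A)=M_\sigma q_A\mathbf{1}[u\notin Z_\sigma]$. So (\ref{lp:metric})--(\ref{lp:link}) hold.

Each $Z_\sigma$ is a cluster or the complement of one. Every $+$ edge that leaves it is therefore misclassified, and $\err_\sigma(e)\le M_\sigma\err_\emptyset(e)$. A child $\pi$ of $\sigma\neq\emptyset$ defines the same cut as $\sigma$ and has $M_\pi\le\beta_\sigma M_\sigma$. Together with $M_{\langle v\rangle}\le1$, this shows that $\err$ is tame.

Set $(\lo^{ik},\hi^{ik})=(\err,0)$ if $\cost_i(\cS)\le\tau_k$, and $(\lo^{ik},\hi^{ik})=(0,\err)$ otherwise. This gives (\ref{lp:split}) and the first inequality in (\ref{lp:cost}). Fewer than $k$ costs exceed $\tau_k$, because $\Top_k(\cost(\cS))\le k\tau_k$. Their sum is thus at most $k\tau_k$, which is the second inequality.
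\qed
\end{proof}

\section{Proof of Lemma~\ref{lem:capacity}}\label{app:capacity}

\begin{proof}
We use induction on the depth; the claim is clear at depth $1$. Let $\pi=(A,B)$ be a child of $\sigma\neq\emptyset$, let $j=j(B)$, and write $\Delta^t$ for $\Delta^t_\sigma$. Since $U_\pi\subseteq U_\sigma$, we have $|U_\pi|\le m_\sigma$. It remains to show that $|U_\pi|\le4s_{j-1}$ when $j\ge1$.

Suppose that $\pi$ was created in round $t_1$ and has received the cells of rounds $t_1,\dots,t_2$. Let $t_0\le t_1$ be the last round up to $t_1$ in which scale $j-1$ was rebuilt. Neither scale $j-1$ nor scale $j$ is rebuilt in rounds $(t_1,t_2]$, as this would retire $\pi$. So at $\sigma$ there are fewer than $\delta s_j^2$ updates in rounds $(t_1,t_2]$, and fewer than $\delta s_{j-1}^2$ in rounds $(t_0,t_2]$.

Call $u$ \emph{dirty} if the entries $(\sigma,u,\cdot)$ have more than $\delta s_j$ updates in $(t_1,t_2]$ or more than $\delta s_{j-1}$ updates in $(t_0,t_2]$. There are fewer than $s_j+s_{j-1}\le2s_{j-1}$ dirty nodes. An entry that is not updated in $(t',t'']$ stays within $\delta$ of one stored value throughout $[t',t'']$, so it varies there by at most $2\delta$. All entries lie in $[0,1]$. Hence, if $u$ is not dirty, $\Delta^t(u,B)$ varies by at most $3\delta$ for $t\in[t_1,t_2]$. Likewise $\Delta^t(u,A')$ varies by at most $3\delta$ for $t\in[t_0,t_2]$, for each center $A'$ of scale $j-1$.

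Let $Q$ be the set of nodes of $U_\pi$ that are not dirty, and suppose that $|Q|\ge2s_{j-1}$. Each $u\in Q$ lies in a cell of $B$ at some time, so $\Delta^{t_1}(u,B)\le6\rho_j+3\delta$. Averaging the triangle inequality over $B$ gives $\Delta^{t_1}(u,v)\le12\rho_j+6\delta$ for all $u,v\in Q$. Fix $u\in Q$. For all but at most $\delta s_{j-1}$ nodes $v\in Q$ we then have
\[
\Delta^{t_0}(u,v)\le12\rho_j+8\delta\le16\rho_j=\rho_{j-1}.
\]
So in round $t_0$ the ball of radius $\rho_{j-1}$ around $u$ has at least $s_{j-1}$ nodes. In particular $t_0$ is not the round in which $\sigma$ was created, since all balls are empty then. By maximality the ball meets some center $A'$ of scale $j-1$. As $A'$ lies in a ball of the same radius, $\Delta^{t_0}(u,A')\le3\rho_{j-1}$. It follows that $\Delta^t(u,A')\le3\rho_{j-1}+3\delta\le4\rho_{j-1}$ for all $t\in[t_0,t_2]$. Then $u$ belongs to none of the cells of $B$, a contradiction. Therefore $|Q|<2s_{j-1}$ and $|U_\pi|\le4s_{j-1}$.
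\qed
\end{proof}

\section{Proof of Lemma~\ref{lem:updates}}\label{app:updates}

\begin{proof}
Let $\ba_t$ be the vector with coordinates $1-\Delta^t_\sigma(u,v)$. It is indexed by all entries $(\sigma,u,v)$ of views created in the first $T$ rounds or initially. We use the inner product that gives this coordinate weight $w_\sigma$. Then $\ba_0=0$, and $\|\ba_T\|^2\le W$ by Lemma~\ref{lem:capacity}. We first show that
\begin{equation}\label{eq:pyth}
\|\ba_t-\ba_s\|^2\le\|\ba_t\|^2-\|\ba_s\|^2\qquad(0\le s<t\le T).
\end{equation}
This is trivial for $s=0$. For $s\ge1$, let $I$ be the set of entries that appear in $F$ in round $s$. Let $P$ be the set of vectors in $\mathbb{R}^I$ that are coordinatewise at least $\max\{0,1-d_\sigma(u,v)\}$ for some feasible solution of round $s$. This set is convex. The vector $\ba_s$ is supported on $I$ and is the point of least norm in $P$. Constraints and terms are never removed, so the restriction of $\ba_t$ to $I$ lies in $P$. Hence $\langle\ba_t-\ba_s,\ba_s\rangle\ge0$, which is (\ref{eq:pyth}).

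Let $\mathcal{D}$ be the family of dyadic intervals $(i2^l,(i+1)2^l]$ contained in $(0,T]$. They have $h$ different lengths. For each length the right side of (\ref{eq:pyth}) telescopes, and the norms $\|\ba_t\|$ are nondecreasing. So
\begin{equation}\label{eq:dyadic}
\sum_{(s,t]\in\mathcal{D}}\|\ba_t-\ba_s\|^2\le hW .
\end{equation}
Now fix one coordinate, with values $a_0,\dots,a_T$. Suppose it is updated in rounds $t_1<\dots<t_N$, and put $t_0=0$. Then $|a_{t_i}-a_{t_{i-1}}|>\delta$ for each $i$. The interval $(t_{i-1},t_i]$ is a disjoint union of at most $2h$ members of $\mathcal{D}$. By Cauchy--Schwarz, the sum of $(a_t-a_s)^2$ over these members is at least $\delta^2/(2h)$. Different $i$ use different members, so
\[
N\le2h\delta^{-2}\sum_{(s,t]\in\mathcal{D}}(a_t-a_s)^2 .
\]
Multiply by $w_\sigma$, sum over the coordinates, and apply (\ref{eq:dyadic}).
\qed
\end{proof}

\section{Proof of Lemma~\ref{lem:stop}}\label{app:stop}

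\begin{proof}
Suppose that $T\le n^{30}$ rounds have been completed, and use the notation of Lemma~\ref{lem:updates}. Then $h\le8\Lambda$. We bound the contribution to $W$ of all children ever created by a view $\sigma\neq\emptyset$ of capacity $m$.

First, every scale $j$ satisfies
\begin{equation}\label{eq:sizes}
m/s_j\le(8m/m_j)^2 .
\end{equation}
For $j=0$ the left side is at most $2$. For $1\le j\le J$ we have $2^{2^{j-1}}<m$, and so $m_j\le4s_{j-1}\le8m/2^{2^{j-1}}$. Since $m/s_j\le2^{2^j}$, (\ref{eq:sizes}) follows.

A rebuild of scale $j$ is triggered by some scale $j'\le j$. Scale $j'$ triggers at most $N_\sigma/(\delta s_{j'}^2)\le N_\sigma/(\delta s_j^2)$ rebuilds. Hence scale $j$ is rebuilt at most $(J+1)N_\sigma/(\delta s_j^2)$ times. By Lemma~\ref{lem:capacity} there are at most $m/s_{j}$ centers at any scale $j'\le j$. So each rebuild creates at most $(J+1)(m/s_j)^2$ children, and each child contributes at most $\eta w_\sigma(m_j/m)^8m^2$ to $W$. By (\ref{eq:sizes}), the children of $\sigma$ contribute in total at most
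\[
\sum_{j=0}^J(J+1)^2\,\frac{\eta w_\sigma N_\sigma}{\delta}\Big(\frac m{s_j}\Big)^4\Big(\frac{m_j}m\Big)^8\le8^8(J+1)^3\,\frac{\eta}{\delta}\,w_\sigma N_\sigma .
\]
The views of depth $1$ contribute at most $n^{11}$. We now use Lemma~\ref{lem:updates}, the bound $J\le\log_2\Lambda$, and $\eta=\delta^3\Lambda^{-3}$ to get
\[
W\le n^{11}+8^8(1+\log_2\Lambda)^3\cdot\frac{2h^2}{\Lambda^3}\,W\le n^{11}+\frac W2 .
\]
Thus $W\le2n^{11}$. Every weight is at least $\eta^L\ge n^{-18}$ by (\ref{eq:params}), so $\sum_\sigma m_\sigma\le2n^{29}$.

Each round other than the last creates a view or adds a node to a domain. There are at most $2\sum_\sigma m_\sigma\le4n^{29}$ such events. The algorithm therefore stops before round $n^{30}$, and $\cT$ always has polynomial size. The coefficients of each quadratic program depend only on the input, the thresholds, the parameters, the capacities and the sizes of the centers. They have polynomial bit length, so each round takes polynomial time.

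Suppose now that a solution is returned. The last round changed no domain and created no view, so the solution covers the final tree and domains. Let $\sigma$ be live with $1\le|\sigma|<L$, and let $u\in U_\sigma$. In the first round that starts with $u\in U_\sigma$, the entry $(\sigma,u,u)$ drops from $1$ to $0$ and is updated. Since $\delta s_J^2\le1$, this causes scale $J$ to be rebuilt. That rebuild and every later one make $\{u\}$ a center, which proves the first property. The second holds because rebuilding a scale also rebuilds all later scales, and because cells are added to the domains in every round.
\qed
\end{proof}

\section{Proof of Lemma~\ref{lem:envelope}}\label{app:envelope}

\begin{proof}
Write $x$ and $D$ for $x_\sigma$ and $d_\sigma$. As $D\le M_\sigma\le1$, the function $\Delta_\sigma$ of the last round equals $D$ on $U_\sigma$. For a center $A$ define
\begin{gather*}
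\kappa(A)=\tfrac12D(u,A)+(\tfrac12-\gamma)\big(x(u)-x(A)\big),\\
P_1(A)=\kappa(A)+8j(A)\rho_0,\qquad P_2(A)=D(u,A)-6\rho_{j(A)} .
\end{gather*}
By (\ref{lp:lip}) we have $|x(u)-x(A)|\le D(u,A)$, so $\gamma D(u,A)\le\kappa(A)\le D(u,A)$. The definition of $y_\sigma$ gives
\begin{align*}
\kappa(A)&=y_\sigma(u,A)+(1-\gamma)\big(x(u)-x(A)\big),\\
D(u,B)&=2y_\sigma(u,B)+x(u)-x(B).
\end{align*}
Combining these with (\ref{lp:link}) and the definition of $b_\pi$, every child $\pi=(A,B)$ satisfies
\begin{equation}\label{eq:score}
T_\pi(x_\pi(u))=x(u)-P_1(A)-\gamma P_2(B)+\xi_\pi .
\end{equation}
Let $P_1^*$ and $P_2^*$ be the minima of $P_1$ and $P_2$ over all centers. Since $\{u\}$ is a center of scale $J$,
\begin{equation}\label{eq:minima}
0\le P_1^*\le8J\rho_0,\qquad -6\rho_0\le P_2^*\le-6\rho_J .
\end{equation}
Call a pair of centers $(A,B)$ \emph{good} if $P_1(A)\le P_1^*+\rho_J$ and $P_2(B)\le P_2^*+\rho_J$. Fix a good pair and put $j=j(B)$. We make three observations.

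First, $u\in\cell(B)$. Indeed $P_2(B)<0$ by (\ref{eq:minima}), so $D(u,B)\le6\rho_j$. If some center $A'$ of scale $j-1$ had $D(u,A')\le4\rho_{j-1}$, we would have $P_2^*\le-2\rho_{j-1}=-32\rho_j$. This is impossible, because $P_2^*\ge P_2(B)-\rho_J\ge-7\rho_j$.

Second, $j(A)\le j$. This follows from
\begin{equation}\label{eq:P1}
\gamma D(u,A)+8j(A)\rho_0\le P_1(A)\le P_1(B)+\rho_J\le(8j+7)\rho_0 .
\end{equation}
By Lemma~\ref{lem:stop}, the pair $(A,B)$ is therefore a child of $\sigma$ whose domain contains $u$.

Third, (\ref{eq:P1}) and $D(u,B)\le6\rho_0$ give
\begin{equation}\label{eq:close}
D(u,A)+2\gamma D(u,B)\le(8J+8)\Lambda\rho_0\le\Lambda^{-23}\le R^2/2 .
\end{equation}

A pair that attains both minima is good, so it is a child. By (\ref{eq:score}) and regularity,
\[
0\le G_\sigma(u)-\big(x(u)-P_1^*-\gamma P_2^*\big)\le\Lambda^3\zeta .
\]
With (\ref{eq:minima}) and (\ref{eq:scales}) this yields $|G_\sigma(u)-x(u)|\le(8J+1)\rho_0\le\Lambda\rho_0/2=\gamma\omega/2$.

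If $\pi=(A,B)$ nearly wins at $u$, then (\ref{eq:score}) and (\ref{eq:scales}) give
\[
\big(P_1(A)-P_1^*\big)+\gamma\big(P_2(B)-P_2^*\big)\le(\Lambda^3+3)\zeta\le\gamma\rho_J .
\]
So the pair is good and $u\in U_\pi$. By (\ref{lp:link}) and (\ref{eq:close}) we have $Rx_\pi(u)\le R^2/2$. If $x(u)\le R/2$, then also
\[
RM_\pi\le(1+2\gamma)x(u)+D(u,A)+2\gamma D(u,B)\le(1+2\gamma)R/2+R^2/2\le R .
\]
This proves the lemma.
\qed
\end{proof}

\section{Proof of Lemma~\ref{lem:charge}}\label{app:charge}

\begin{proof}
Assume $\mathcal{G}$. We first show, by induction from the leaves, that for all $\sigma\neq\emptyset$ and all $u$,
\begin{equation}\label{eq:error}
|\tilde x_\sigma(u)-x_\sigma(u)|\le(1+\gamma)\omega .
\end{equation}
For a child $\pi$, the bound (\ref{eq:error}) implies
\begin{equation}\label{eq:Terror}
|T_\pi(\tilde x_\pi(u))-T_\pi(x_\pi(u))|\le R(1+\gamma)\omega\le\zeta/2 .
\end{equation}
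So if line~\ref{line:rec} of Algorithm~\ref{alg:round} applies to $\sigma$ and $u$, then $\tilde x_\sigma(u)$ is within $\omega+\zeta/2$ of $G_\sigma(u)$. Lemma~\ref{lem:envelope} and $\zeta\le\gamma\omega$ now give (\ref{eq:error}). If that line does not apply, there is no error.

Say that a child $\pi$ of $\sigma$ \emph{leads} at $u$ if $T_\pi(\tilde x_\pi(u))$ is within $\zeta$ of its maximum over the children of $\sigma$. By (\ref{eq:Terror}), such a child has $T_\pi(x_\pi(u))\ge G_\sigma(u)-2\zeta$. The child of the root to which $u$ is assigned leads at $u$.

\emph{Negative edges.} Suppose that $u$ is assigned to $\langle v\rangle$. The child $\langle u\rangle$ shows that $G_\emptyset(u)\ge0$. Hence $\xi_{\langle v\rangle}-\frac{R^2}2d(u,v)\ge-2\zeta$, and (\ref{eq:scales}) gives $d(u,v)\le2\delta/R^2\le1/4$. Every cluster thus has diameter at most $1/2$. A misclassified $-$ edge has $\err_\emptyset(e)\ge1/2>\theta$, and the root is active for it.

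\emph{Positive edges.} Let $e=(u,v)\in E^+$ be separated by $\cC$. Suppose, for a contradiction, that $d_\sigma(u,v)\le\theta$ for every view $\sigma$ that is active for $e$. Say that $\pi\neq\emptyset$ \emph{splits} $e$ if the closed interval between $\Psi_\pi(\tilde x_\pi(u))$ and $\Psi_\pi(\tilde x_\pi(v))$ meets $\zeta\mathbb{Z}$. We use the following claim.

\smallskip
\emph{If $\sigma$ is active for $e$, and a child $\pi$ of $\sigma$ splits $e$ and leads at $u$ or at $v$, then $\pi$ is active for $e$.}
\smallskip

\noindent By (\ref{eq:childlip}), both $T_\pi(x_\pi(\cdot))$ and $G_\sigma$ differ by at most $2\theta$ between $u$ and $v$. Since $4\theta\le\zeta$, the child $\pi$ nearly wins at both nodes. Also $|x_\pi(u)-x_\pi(v)|\le2\theta/R\le\gamma\omega$. With (\ref{eq:error}), every number between $\tilde x_\pi(u)$ and $\tilde x_\pi(v)$ is within $(1+2\gamma)\omega$ of both $x_\pi(u)$ and $x_\pi(v)$. One of these numbers is mapped into $\zeta\mathbb{Z}$ by $\Psi_\pi$. This proves the claim.

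The nodes $u$ and $v$ are assigned to two different children of the root. Ties are broken by a fixed order, so for one of these two children the value $\lfloor T_\pi(\tilde x_\pi(\cdot))/\zeta\rfloor$ differs between $u$ and $v$. That child splits $e$, and by the claim it is active for $e$.

Now suppose that $\sigma\ne\emptyset$ is active for $e$ and splits it. Then $|\sigma|<L$ by $\mathcal{G}$, and line~\ref{line:rec} applies to both $u$ and $v$ by (\ref{eq:active}). Assume by symmetry that $\tilde x_\sigma(u)\ge\tilde x_\sigma(v)$, and let $\pi$ attain the maximum at $u$. Then
\[
o_\sigma+T_\pi(\tilde x_\pi(u))=\tilde x_\sigma(u)\ge\tilde x_\sigma(v)\ge o_\sigma+T_\pi(\tilde x_\pi(v)).
\]
Applying $\Psi_\sigma$ shows that the interval of $\pi$ contains the interval of $\sigma$. So $\pi$ splits $e$, and by the claim it is active for $e$. Repeating this step produces an active view of depth $L$, which contradicts $\mathcal{G}$.
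\qed
\end{proof}

\section{Proof of Lemma~\ref{lem:branch}}\label{app:branch}

\begin{proof}
Let $Y$ be the number of children of $\sigma$ that nearly win at $u$. Following \cite{MPX13}, we show that $\Pr[Y>a]\le\gamma^a$ for every integer $a\ge1$. We may assume that $\sigma$ has more than $a$ children. Rank them by the value $T_\pi(x_\pi(u))$, breaking ties by a fixed order. Condition on the set $S$ of the top $a$ children and on the shifts of all the others, and let $z$ be the largest value outside $S$. This conditioning only imposes a separate lower bound on each shift in $S$, and at that lower bound the child's value is at least $z$. If $Y>a$, then all values in $S$ are at most $z+3\zeta$. The shifts are memoryless, so each does this independently with probability at most $4\cdot\gamma/4$. This proves the bound, and hence $\Ex[Y]\le1/(1-\gamma)$.

An irregular view has no active children, so $n_\sigma(u)\le\Lambda$. For the root we have $\beta_\emptyset\Ex[n_\emptyset(u)]\le\Ex[Y]\le1+7\gamma$.

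Let $\sigma\ne\emptyset$. Fix the randomness of the views of smaller depth and the shifts of the children of $\sigma$, leaving only $o_\sigma$ random. The set $\Psi_\sigma^{-1}(\zeta\mathbb{Z})$ is an arithmetic progression with difference $\zeta R^{-|\sigma|}\ge4\omega$. A child $\pi$ is active for $u$ only if $o_\sigma+T_\pi(x_\pi(u))$ is within $R(1+2\gamma)\omega$ of this progression. As $o_\sigma$ ranges over an interval of length $2\omega$, at most one point of the progression is relevant. So at most $2(1+2\gamma)/\gamma+1$ of the $2/(\gamma R)$ values of $o_\sigma$ make $\pi$ active. The probability is thus at most $(1+3\gamma)R$, and
\[
\beta_\sigma\Ex[n_\sigma(u)]\le\frac{(1+2\gamma)(1+3\gamma)}{1-\gamma}\le1+7\gamma .
\]

It remains to bound $\Pr[\mathcal{G}]$. A shift exceeds $\Lambda^3\zeta$ with probability at most $e^{-\Lambda^2/4}$, and $\Pr[Y>\Lambda]\le\Lambda^{-\Lambda}$. Both are smaller than any inverse polynomial in $n$, and the tree has polynomial size. So all views are regular with probability $1-o(1)$. The expected number of views of depth $L$ that are active for $u$ is at most $(1+7\gamma)^LR^{L-1}\le2\Lambda^{11}n^{-2}$. A union bound over $u$ finishes the proof.
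\qed
\end{proof}

\section{Proof of Lemma~\ref{lem:tail}}\label{app:tail}

\begin{proof}
Let $X_\sigma$ be the sum of $c_e\phi_\sigma(e)$ over the edges $e$ for which $\sigma$ is active. Let $X'_\sigma$ be the sum of $X_\pi$ over the children of $\sigma$, and let $X^j=\sum_{|\sigma|=j}X_\sigma$. Fix one endpoint $u_e$ of each edge. Since $\phi$ is tame,
\[
X'_\sigma\le\sum_{e:\ \sigma\text{ active for }e}c_e\,\phi_\sigma(e)\,\beta_\sigma n_\sigma(u_e).
\]
Condition on the randomness of the views of depth less than $j$. This fixes $X_\sigma$ for all views of depth $j$. The variables $X'_\sigma$ of these views are then independent, since each depends only on the randomness of its own view. By Lemma~\ref{lem:branch},
\begin{equation}\label{eq:step}
\Ex[X'_\sigma]\le(1+7\gamma)X_\sigma,\qquad X'_\sigma\le2\Lambda X_\sigma/R .
\end{equation}
The first inequality and (\ref{eq:params}) give $\Ex[X^j]\le2X^0$ for every $j\le L$. Summing over $j$ proves the bound on the expectation.

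Now assume that $\sum_ec_e\phi_\sigma(e)\le\tau M_\sigma$ for all $\sigma$. An active view has mass at most $1$ by (\ref{eq:active}), so $X_\sigma\le\tau$. By (\ref{eq:step}), $X'_\sigma\le H$, where $H=2\Lambda^{12}\tau$. For $0\le\nu\le\gamma/H$ and $z\in[0,H]$ we have $e^{\nu z}\le1+(1+\gamma)\nu z$. Under the same conditioning, independence gives
\[
\Ex\big[e^{\nu X^{j+1}}\big]\le\prod_{|\sigma|=j}\big(1+(1+\gamma)(1+7\gamma)\nu X_\sigma\big)\le e^{(1+9\gamma)\nu X^j}.
\]
Start with $\nu=\gamma/(2H)$ and iterate down to depth $0$. By (\ref{eq:params}) the parameter never exceeds $2\nu=\gamma/H$. So $\Ex[e^{\nu X^j}]\le e^{2\nu\tau}\le2$ for each $j\le L$. By Markov's inequality, $X^j$ exceeds $\Lambda/\nu=4\Lambda^{14}\tau$ with probability at most $2e^{-\Lambda}\le2n^{-4}$. A union bound over the $L+1\le\Lambda/4$ depths completes the proof.
\qed
\end{proof}

\section{Proof of Theorem~\ref{thm:gap}}\label{app:gap}

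The natural LP for a target value $\tau$ has variables $d(u,v)\in[0,1]$. Its constraints are the triangle inequalities, $d(s,t)=1$, and $\sum_vc_{uv}d(u,v)\le\tau$ for each $u$. The $r$-round Sherali--Adams relaxation multiplies each constraint by every product of at most $r$ factors of the form $d(u,v)$ or $1-d(u,v)$. On a cut, such a product is determined by the sides of at most $2r$ nodes. A distribution over $s$--$t$ cuts therefore gives a feasible solution if it has the following property: conditioned on any positive-probability assignment of sides to at most $2r$ nodes, the expected cut weight at each node is at most $\tau$.

\begin{proof}
Let $T=N^{2r+1}$ and take layers $H_0,\dots,H_T$ of $N$ \emph{hubs} each. For $g=1,\dots,T$, join each hub of $H_{g-1}$ to each hub of $H_g$ by a path of two unit edges through a new \emph{middle} node. These paths form \emph{gap} $g$. Join $s$ to $H_0$ and $t$ to $H_T$ by edges of weight $N$. The graph has $O(N^{2r+3})$ nodes.

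Every $s$--$t$ cut has value at least $N/8$. This is clear if it cuts an edge of weight $N$. Otherwise let $H_g$ be the first layer with fewer than half of its hubs on the side of $s$. At least $N^2/4$ paths of gap $g$ are cut, and every cut edge on them touches one of $2N$ hubs.

We now define the distribution. Choose $g^*$ uniformly from $\{1,\dots,T\}$. By default, the layers before $H_{g^*}$ are on the side of $s$, the other layers are on the side of $t$, and a middle node of gap $g$ has the default side of $H_{g-1}$. Mark each middle node, and each hub outside $H_0\cup H_T$, independently with probability $1/N$. Move each marked hub to the other side. Move a middle node if exactly one of the following holds: it is marked, or at least one of its two hubs is marked. No edge of weight $N$ is ever cut.

Let $\mathcal{E}$ be a positive-probability assignment of sides to at most $2r$ nodes. Given $g^*$, reveal first the marks of the hubs and then those of the middle nodes. Each of the specified nodes takes its required side with conditional probability at least $1/N$. So $\Pr[\mathcal{E}]\ge N^{-2r}$, and $\Pr[g^*=g\mid\mathcal{E}]\le N^{2r}/T=1/N$ for every $g$.

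Consider a hub $u$, conditioned on $\mathcal{E}$. It touches at most two gaps and has $N$ edges in each. So its edges in gap $g^*$ contribute at most $2$ in expectation. In any other gap, an edge from $u$ to a middle node is cut only if that node or its other hub is marked. At most $4N$ marks matter in this way. Given $g^*$, the event $\mathcal{E}$ depends on at most $6r$ marks, and each remaining mark is still present with probability at most $1/N$. These edges thus contribute at most $6r+4$. A middle node has only two unit edges. Hence the relaxation is feasible for $\tau=6r+6$, while the optimum is at least $N/8$.
\qed
\end{proof}

\end{document}
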